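\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz-cd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fAlg}{\mathfrak{Alg}}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Mfld}{\mathrm{Mfld}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator*{\colim}{colim}

\title[$\E_3$-Algebras and Exotic Four-Manifolds]{Field Theories from $\E_3$-Algebras Do Not Detect Exotic Simply Connected Four-Manifolds}
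\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study four-dimensional topological quantum field theories that extend the factorization homology of an $\E_3$-algebra. By the cobordism hypothesis, these include all theories valued in the higher Morita category of $\E_3$-algebras in a symmetric monoidal $\infty$-category $\C$. We prove that such a theory takes the same value on any two homeomorphic simply connected closed smooth $4$-manifolds. We also show that its value on a contractible $4$-manifold depends only on the boundary. No linearity, finiteness or semisimplicity is assumed of $\C$, so the result applies to algebras over ring spectra as well as to $\E_3$-monoidal higher categories.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The higher Morita categories of $\E_n$-algebras were built in large part to serve as targets for extended topological quantum field theories (TQFTs). In this paper we ask what the resulting theories know about manifolds in the case of most topological interest, that of smooth $4$-manifolds. We show that for simply connected closed manifolds they know only the intersection form, whatever $\infty$-category the algebras are taken in. We state the results first, and then describe their place among other results on field theories and smooth structures.

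\subsection{Summary of Results}

Let $\C$ be a symmetric monoidal $\infty$-category. We call $\C$ \emph{nice} if it has sifted colimits and the tensor product preserves them in each variable. Haugseng \cite{Hau} assembles the $\E_n$-algebras in $\C$ and their iterated bimodules into a symmetric monoidal $(\infty,n+1)$-category $\fAlg_n(\C)$.

Each $\E_n$-algebra $A$ defines an $n$-dimensional extended TQFT, which sends a framed manifold $M$ to the factorization homology $\int_M A$ \cite{LurieCob,Sch}. Lurie proposed a criterion for $A$ to be $(n+1)$-dualizable, and so to define a theory in one dimension higher; it is recalled as a conjecture in \cite[\S 1.3]{Hau}. The criterion has now been proved by Bustillo Vazquez \cite{BV} and by Scheimbauer, Steffens and Stewart \cite{SSS}. It is therefore known which algebras give $(n+1)$-dimensional theories, and the next question is which manifold invariants they give.

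For $n=3$ an oriented theory of this kind assigns an endomorphism $Z(W)$ of the unit of $\C$ to each closed oriented smooth $4$-manifold $W$. There is a great deal of freedom here.
\begin{itemize}
\item If $\C$ is the $\infty$-category of modules over a commutative ring spectrum $R$, then $Z(W)$ is an element of $\pi_0R$.
\item If $\C$ is the $\infty$-category of presentable stable $k$-linear $\infty$-categories, then $A$ is an $\E_3$-monoidal dg category and $Z(W)$ is a chain complex.
\item If the objects of $\C$ are higher categories, then $Z(W)$ can itself be a category or a higher category.
\end{itemize}
One might hope that some choice of $\C$, perhaps a universal one, makes $Z$ sensitive to exotic smooth structures. Our main theorem says that this does not happen for simply connected manifolds.

We need very little of the structure of an extended theory. An \emph{extension} of an $\E_3$-algebra $A$ is a symmetric monoidal functor $Z$ from the oriented $4$-dimensional bordism category to the homotopy category $h\C$, which agrees with $\int_{(-)}A$ on closed $3$-manifolds and is local in a weak sense. The precise conditions are in Definition~\ref{defn:ext}.

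\begin{thm}\label{thm:main}
Let $A$ be an $\E_3$-algebra in a nice symmetric monoidal $\infty$-category $\C$, and let $Z$ be an extension of $A$.
\begin{enumerate}[(i)]
\item If $W_0$ and $W_1$ are simply connected closed oriented smooth $4$-manifolds with isomorphic intersection forms, then $Z(W_0)=Z(W_1)$. In particular, this holds if they are related by an orientation-preserving homeomorphism.
\item If $X_0$ and $X_1$ are compact contractible oriented smooth $4$-manifolds, regarded as bordisms from the same $3$-manifold $Y$ to $\emptyset$, then $Z(X_0)=Z(X_1)$.
\end{enumerate}
\end{thm}

These are equalities in $h\C$. In the second example above, for instance, (i) says that two chain complexes are quasi-isomorphic. By (i), $Z$ cannot distinguish a homotopy $4$-sphere from $S^4$, or a homotopy $K3$ surface from $K3$. By (ii), $Z$ is unchanged by a cork twist in any bordism, with any fundamental group.

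In \S\ref{subsec:morita} we check that theories valued in the Morita category are extensions, which gives:

\begin{cor}\label{cor:morita}
Let $\mathcal{Z}\colon \Bord^{\mathrm{or}}_{(\infty,4)}\to\fAlg_3(\C)$ be an oriented extended TQFT. Suppose its restriction to $\Bord^{\mathrm{fr}}_{(\infty,3)}$ is the factorization homology theory of an $\E_3$-algebra. Then the conclusions of Theorem~\ref{thm:main} hold for $\mathcal{Z}$.
\end{cor}

By the cobordism hypothesis \cite[Theorems 2.4.6 and 4.1.24]{LurieCob}, the assumption on the restriction holds for every $\mathcal{Z}$, the algebra being the value of $\mathcal{Z}$ on a point. The proof of Theorem~\ref{thm:main} does not use the cobordism hypothesis.

Theorem~\ref{thm:main} is deduced from a symmetry that is not visible in the bordism category. We prove it in \S\ref{sec:monodromy}.

\begin{thm}\label{thm:symmetry}
Let $Z$ be an extension of $A$. Let $Y$ be a framed integral homology $3$-sphere, and let $X\colon Y\to\emptyset$ be a simply connected spin bordism. Suppose a perfect group $G$ acts on $Y$ by diffeomorphisms that preserve the framing. Then $Z(X)\circ Z(g)=Z(X)$ for every $g\in G$.
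\end{thm}

The action of $G$ is not assumed to extend over $X$.

The idea of the proof is as follows. The map $Z(X)\colon\int_YA\to\one$ amounts to a family of maps $A^{\otimes k}\to\one$, parametrized by configurations of $k$ points in $Y$. Moving one point around a loop gives a monodromy. Since $X$ is simply connected, the loop becomes null-homotopic after surgeries on $Y$, but it may link the surgery curves. However, the contribution of a surgery curve lies in a colimit of point insertions, and in dimension three a loop cannot link finitely many points.

We deduce that the monodromy extends over a pronilpotent completion. As $\pi_1Y$ is perfect, this forces the monodromy to be trivial. Thus $Z(X)$ factors through the plus constructions of the configuration spaces, and on these a perfect group acts trivially. To obtain Theorem~\ref{thm:main} we let the binary icosahedral group permute $120$ contractible manifolds.

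\subsection{Field Theories and Smooth Structures}

The search for a TQFT that detects exotic $4$-manifolds is a long-standing theme of the subject; see the introduction of \cite{Reu}. Freedman, Kitaev, Nayak, Slingerland, Walker and Wang \cite{FKNSWW} showed that unitary theories cannot distinguish smoothly $s$-cobordant manifolds. Reutter \cite{Reu} showed that semisimple theories are invariant under stable diffeomorphism. He also showed that once-extended theories with the usual linear targets over an algebraically closed field are semisimple.

Reutter's argument proves that connected sum with $S^2\times S^2$ is an invertible operation. For derived or higher-categorical targets this fails (Example~\ref{ex:sigma}). Such targets are therefore the natural place to look for stronger invariants, and they do contain some. Ren and Willis \cite{RW} distinguished an exotic pair of simply connected $4$-manifolds with boundary using the skein lasagna modules of Morrison, Walker and Wedrich \cite{MWW}. The input to that construction is a \emph{braided} monoidal $2$-category, and its skeins are surfaces.

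Corollary~\ref{cor:morita} gives a reason why such an input should be no more commutative than $\E_2$. Once the value on a point is an $\E_3$-algebra, the simply connected exotic pairs are lost, at every categorical level. Our proof has no analogue for $\E_2$-algebras, since loops in a surface do link points.

Theorem~\ref{thm:main} does not contain Reutter's theorem, which allows all fundamental groups and theories that are not extended. We do not know whether an extension can distinguish homeomorphic manifolds that are not simply connected and are not related as in Theorem~\ref{thm:main}(ii).

\subsection{Related Work}

The closest earlier result is due to Knudsen and Kupers \cite{KK}, following work of Arone and Szymik \cite{AS}. They show that embedding calculus, and hence $4$-dimensional factorization homology, does not distinguish homeomorphic simply connected $4$-manifolds. There the invariant of $W$ is a colimit over discs in $W$, formed from an $\E_4$-algebra. In our situation $A$ is only an $\E_3$-algebra and $Z(W)$ is produced from duality data. We have no such formula for it, and our argument is a different one.

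Other limits on what field theories detect are proved in \cite{RSP,GRW}. H\"ohn \cite{Hohn} gives a state sum that distinguishes a non-orientable exotic pair, which is outside the range of our results.

Several ingredients of the proof are borrowed.
\begin{itemize}
\item Approximating the complement of a subset by complements of finite sets is the method of Tillmann and Weiss \cite{TW}.
\item Lemma~\ref{lem:serre} adapts Serre's proof that the commutator subgroup of a finitely generated pro-$p$ group is closed.
\item Summing a cork with trivially embedded copies goes back to Matveyev \cite{Mat}. Arranging the copies along an orbit of a finite subgroup of $SO(4)$ is the construction of Auckly, Kim, Melvin and Ruberman \cite{AKMR}.
\end{itemize}

\subsection{Overview}

In \S\ref{sec:ext} we recall factorization homology, define extensions, and show that Morita-valued theories are examples. In \S\ref{sec:perfect} we prove the homotopy-theoretic statements about perfect groups that we need; no manifolds appear there. We apply them in \S\ref{sec:monodromy} to the monodromy of $Z(X)$, and prove Theorem~\ref{thm:symmetry}. Finally, in \S\ref{sec:corks} we combine this with the cork theorem to prove Theorem~\ref{thm:main}.

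\subsection{Notation and Terminology}

Limits, colimits and fibres of spaces are meant in the $\infty$-categorical sense. We pass to a larger universe when the mapping spaces of $\C$ require it. We also use the following conventions.
\begin{itemize}
\item All manifolds are smooth. A framed manifold is oriented by its framing.
\item $\Bord(4)$ is the category of closed oriented $3$-manifolds and diffeomorphism classes of oriented bordisms. If $g$ is a diffeomorphism of $3$-manifolds, $Z(g)$ is the value of $Z$ on its mapping cylinder.
\item Homology has integer coefficients unless we say otherwise.
\item A group is \emph{perfect} if it equals its commutator subgroup. We put $[a,b]=aba^{-1}b^{-1}$.
\item $\C$ is a nice symmetric monoidal $\infty$-category with unit $\one$.
\end{itemize}

\section{Extensions of Factorization Homology}\label{sec:ext}

This section sets up the class of field theories that we study. In \S\ref{subsec:fh} we recall how maps out of factorization homology are described by configuration spaces. In \S\ref{subsec:defn} we define extensions, and in \S\ref{subsec:morita} we relate them to the Morita category.

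\subsection{Factorization Homology and Configuration Spaces}\label{subsec:fh}

Let $\Mfld$ be the $\infty$-category of framed $3$-manifolds and framed embeddings, which is symmetric monoidal under disjoint union. Let $\Disc$ be the full subcategory of finite disjoint unions of copies of $\RR^3$. An $\E_3$-algebra is a symmetric monoidal functor $A\colon\Disc\to\C$, and we also write $A$ for its value on $\RR^3$. Its factorization homology is the sifted colimit
\[ \int_M A=\colim_{(D\to M)\in\Disc_{/M}}A(D). \]
For a compact manifold with boundary we use this notation for the interior. We write $E_M$ for the presheaf $D\mapsto\Map_{\Mfld}(D,M)$ on $\Disc$.

We use the following standard facts; see \cite{AF} and \cite[\S 5.5]{HA}.
\begin{enumerate}[(F1)]
\item The functor $M\mapsto\int_MA$ is symmetric monoidal and extends $A$. In particular, the empty embedding gives a unit map $\one\to\int_MA$.
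\item If $Y=U\cup_\Sigma N$ is a decomposition along a closed surface, then the map $\int_UA\otimes\int_NA\to\int_YA$ induced by the inclusions exhibits $\int_YA$ as the relative tensor product over $\int_{\Sigma\times\RR}A$.
\item If $D$ has $k$ components, evaluation at the origins is an equivalence from $E_M(D)$ to the ordered configuration space $\Conf_k(M)$.
\end{enumerate}

For $T\in\C$, let $h_T$ be the presheaf $D\mapsto\Map_\C(A(D),T)$. The presheaf $E_M$ is the colimit of the representable presheaves indexed by $\Disc_{/M}$, so there is a natural equivalence
\begin{equation}\label{eq:yoneda}
\Map_\C\Bigl(\int_MA,\,T\Bigr)\simeq\Map_{\mathcal{P}(\Disc)}(E_M,h_T).
\end{equation}
Thus a map $f\colon\int_MA\to T$ gives maps of spaces
\[ f_k\colon\Conf_k(M)\to\Map_\C(A^{\otimes k},T),\qquad k\geq 0. \]
The diagonals of $M^k$ have codimension three. If $M$ is connected, it follows that $\Conf_k(M)$ is connected and that
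\begin{equation}\label{eq:pi1}
\pi_1\Conf_k(M)\cong(\pi_1M)^k.
\end{equation}

\subsection{Extensions}\label{subsec:defn}

To state the locality condition we need a name for bordisms in which part of the $3$-manifold does not change.

\begin{defn}\label{defn:product}
Let $Y_0=U\cup_\Sigma N_0$ and $Y_1=U\cup_\Sigma N_1$ be closed framed $3$-manifolds, where $U$, $N_0$ and $N_1$ are compact with common boundary $\Sigma$. Assume the two framings agree on $U$. An oriented bordism $V\colon Y_0\to Y_1$ is a \emph{product over $U$} if it is the union of $U\times[0,1]$ and an oriented bordism with corners $N$ from $N_0$ to $N_1$, glued along $\Sigma\times[0,1]$.
\end{defn}

\begin{defn}\label{defn:ext}
An \emph{extension} of an $\E_3$-algebra $A$ is a symmetric monoidal functor $Z\colon\Bord(4)\to h\C$, together with an isomorphism $Z(Y)\cong\int_YA$ for each closed framed $3$-manifold $Y$. We require the following two conditions.
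\begin{enumerate}[(1)]
\item If $g\colon Y\to Y$ is a diffeomorphism that preserves the framing, then $Z(g)$ corresponds to the map $\int_gA$.
\item If $V\colon Y_0\to Y_1$ is a product over $U$, then there is a map $z\colon\int_{N_0}A\to\int_{N_1}A$ such that the square
\[
\begin{tikzcd}
\int_UA\otimes\int_{N_0}A \arrow[r,"\id\otimes z"]\arrow[d] & \int_UA\otimes\int_{N_1}A\arrow[d]\\
\int_{Y_0}A\arrow[r,"Z(V)"] & \int_{Y_1}A
\end{tikzcd}
\]
commutes in $h\C$. Here the vertical maps are induced by the inclusions.
\end{enumerate}
\end{defn}

\begin{example}\label{ex:sigma}
Let $\C$ be the $\infty$-category of presentable $\infty$-categories, and let $\mathcal{S}$ denote the $\infty$-category of spaces. For a space $K$, take $A$ to be the commutative algebra $\mathcal{S}_{/K}$. Then $\int_MA\simeq\mathcal{S}_{/\Map(M,K)}$ for compact $M$. Let a bordism $V$ act by pullback and pushforward along
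\[ \Map(Y_0,K)\leftarrow\Map(V,K)\to\Map(Y_1,K). \]
This defines an extension, in which condition (2) is an instance of base change. Its value on a closed $4$-manifold $W$ is the space $\Map(W,K)$. For $K=\mathbb{CP}^\infty$, connected sum with $S^2\times S^2$ multiplies this space by $\ZZ^2$, which is not an invertible operation.
\end{example}

\subsection{Theories Valued in the Morita Category}\label{subsec:morita}

Passing twice to endomorphisms of the unit turns $\fAlg_3(\C)$ into $\fAlg_1(\C)$, and doing so once more gives $\C$ \cite[\S 5.5]{Hau}. An oriented extended TQFT $\mathcal{Z}$ valued in $\fAlg_3(\C)$ therefore assigns algebras to closed surfaces, bimodules to $3$-dimensional bordisms, and bimodule maps to $4$-dimensional bordisms with corners. In particular, it restricts to a symmetric monoidal functor $Z\colon\Bord(4)\to h\C$.

In these dimensions the factorization homology theory of $A$ has the following description \cite{LurieCob,Sch}. It sends a closed surface $\Sigma$ to the algebra $\int_{\Sigma\times\RR}A$, and a $3$-dimensional bordism $M$ to the bimodule $\int_MA$. Diffeomorphisms act by functoriality, and compatibility with composition is given by (F2).

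\begin{propn}\label{propn:morita}
If the restriction of $\mathcal{Z}$ to $\Bord^{\mathrm{fr}}_{(\infty,3)}$ is equivalent to the factorization homology theory of $A$, then $Z$ is an extension of $A$.
\end{propn}

\begin{proof}
The equivalence gives isomorphisms $Z(Y)\cong\int_YA$, and its naturality gives condition (1).

For (2), regard $N_0$ and $N_1$ as bordisms $\emptyset\to\Sigma$, and $U$ as a bordism $\Sigma\to\emptyset$. Then $N$ is a morphism from $N_0$ to $N_1$ in the oriented bordism category, and $V$ is its horizontal composite with the identity of $U$. Put $S=\int_{\Sigma\times\RR}A$. Transporting $\mathcal{Z}(N)$ along the equivalence gives a map of $S$-modules $z\colon\int_{N_0}A\to\int_{N_1}A$.

Horizontal composition in $\fAlg_1(\C)$ is the relative tensor product, so $Z(V)$ is identified with $\id\otimes_Sz$. By (F2), the vertical maps in (2) are the canonical maps to the relative tensor products. Hence the square commutes.
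\end{proof}

Corollary~\ref{cor:morita} follows from this proposition and Theorem~\ref{thm:main}.

\section{Perfect Groups and Limits of Spaces}\label{sec:perfect}

A limit of simply connected spaces need not be simply connected. The main result of this section, Proposition~\ref{propn:limit}, says that it still behaves as if it were when it is tested against finitely generated perfect groups. We prove the underlying group theory in \S\ref{subsec:pronil} and the proposition in \S\ref{subsec:limit}. In \S\ref{subsec:acyclic} we record a factorization property of acyclic maps.

\subsection{Pronilpotent Completions}\label{subsec:pronil}

Let $\Phi$ be the free group on $x_1,\dots,x_m$, with lower central series $\Phi=\gamma_1\supset\gamma_2\supset\cdots$. Its pronilpotent completion is $\widehat\Phi=\lim_j\Phi/\gamma_j$. The group $\Phi$ has many perfect quotients, but the next lemma shows that the non-trivial ones never extend over $\widehat\Phi$.

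\begin{lemma}\label{lem:serre}
Let $\rho\colon\widehat\Phi\to\Pi$ be a homomorphism of abstract groups. If $\rho(\Phi)$ is perfect, then $\rho$ is trivial.
\end{lemma}

\begin{proof}
Since $\rho(\Phi)=\rho(\gamma_2)$, we can choose $r_i\in x_i\gamma_2$ with $\rho(r_i)=1$. It is enough to show that every $w\in\widehat\Phi$ has the form
\[ w=r_1^{a_1}\cdots r_m^{a_m}\,[r_1,g_1]\cdots[r_m,g_m],\qquad a_i\in\ZZ,\quad g_i\in\widehat\Phi. \]
The $r_i$ form a basis of $\Phi/\gamma_2$, so we may assume that $w$ is trivial in this quotient. We construct elements $g_i^{(j)}\in\Phi$ for $j\geq1$ such that
\[ w\equiv\prod_i[r_i,g_i^{(j)}]\pmod{\gamma_{j+1}},\qquad g_i^{(j+1)}\in g_i^{(j)}\gamma_j. \]

Take $g_i^{(1)}=1$. Given the $g_i^{(j)}$, the two sides of the congruence differ in $\Phi/\gamma_{j+2}$ by an element $e$ of the central subgroup $\gamma_{j+1}/\gamma_{j+2}$. The commutator induces a bilinear map
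\[ \Phi/\gamma_2\times\gamma_j/\gamma_{j+1}\to\gamma_{j+1}/\gamma_{j+2} \]
whose image generates the target. Hence $e=\prod_i[r_i,h_i]$ for some $h_i\in\gamma_j$. We have $[r,gh]=[r,g]\cdot g[r,h]g^{-1}$, and each $[r_i,h_i]$ is central modulo $\gamma_{j+2}$. So we may take $g_i^{(j+1)}=g_i^{(j)}h_i$.

The sequences $g_i^{(j)}$ converge in $\widehat\Phi$, and their limits are the required $g_i$.
\end{proof}

\subsection{Loops in a Limit}\label{subsec:limit}

We use the integral completion of Bousfield and Kan. This is an endofunctor $\ZZ_\infty$ of the $\infty$-category of spaces, with a natural map $S\to\ZZ_\infty S$. It has the following properties.
\begin{enumerate}[(B1)]
\item If $S$ is simply connected, then $S\to\ZZ_\infty S$ is an equivalence \cite[Chapter V, \S 3]{BK}.
\item If $B$ is a finite wedge of circles with fundamental group $\Phi$, then the map $\pi_1B\to\pi_1\ZZ_\infty B$ is the completion map $\Phi\to\widehat\Phi$ \cite[IV.5.3]{BK}.
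\item If $S$ is connected and $\pi_1S$ is perfect, then $\ZZ_\infty S$ is simply connected and $S\to\ZZ_\infty S$ is an isomorphism on homology \cite[VII.3.2]{BK}.
\end{enumerate}
In case (B3), $\ZZ_\infty S$ is Quillen's plus construction.

\begin{propn}\label{propn:limit}
Let $(T_j)_{j\in\mathcal{J}}$ be a diagram of spaces and $B$ a finite wedge of circles. Suppose given maps
\[ B\xrightarrow{\ b\ }\lim_{j\in\mathcal{J}}T_j\longrightarrow T' \]
such that each component $B\to T_j$ of $b$ is trivial on $\pi_1$. If the image of $\pi_1B$ in $\pi_1T'$ is perfect, then it is trivial.
\end{propn}

\begin{proof}
The base point of $B$ makes $(T_j)$ a diagram of pointed spaces. Let $\widetilde T_j$ be the universal cover of the base point component of $T_j$, which is functorial in $j$. The space of pointed maps $B\to\widetilde T_j$ is the union of those components of the space of pointed maps $B\to T_j$ on which the map is trivial on $\pi_1$. So the cone $(B\to T_j)_j$ lifts to a cone $(B\to\widetilde T_j)_j$.

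Applying $\ZZ_\infty$ and using (B1), we extend this to a cone $(\ZZ_\infty B\to\widetilde T_j)_j$. Therefore $b$ factors through $\ZZ_\infty B$. By (B2), the homomorphism $\pi_1B\to\pi_1T'$ extends over the pronilpotent completion, and Lemma~\ref{lem:serre} applies.
\end{proof}

\subsection{Acyclic Maps}\label{subsec:acyclic}

A map of spaces is \emph{acyclic} if its fibres have the homology of a point. Acyclic maps are stable under base change, and they are isomorphisms on homology. Conversely, a homology isomorphism with simply connected target is acyclic \cite{HH}. In particular, the map in (B3) is acyclic.

\begin{lemma}\label{lem:factor}
Let $u\colon E\to F$ and $f\colon E\to H$ be maps of presheaves of spaces on a small $\infty$-category. Suppose that for every object $D$,
\begin{enumerate}[(a)]
\item $F(D)$ is simply connected and $u(D)$ is an isomorphism on homology,
\item $f(D)$ is trivial on $\pi_1$.
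\end{enumerate}
Then $f$ factors through $u$ up to homotopy.
\end{lemma}

\begin{proof}
Let $H'=F\amalg_EH$. It suffices to show that $H(D)\to H'(D)$ is an equivalence for every $D$. The space $E(D)$ is connected, so this map is a bijection on components. By van Kampen's theorem and (b), it is an isomorphism on fundamental groups.

If $L$ is a local system on $H'(D)$, then excision gives
\[ H_*(H'(D),H(D);L)\cong H_*(F(D),E(D);L). \]
The right-hand side vanishes by (a), because $L$ is constant on $F(D)$. The claim now follows from Whitehead's theorem.
\end{proof}

\section{The Monodromy of a Filling}\label{sec:monodromy}

Throughout this section $Z$ is an extension of $A$. In \S\ref{subsec:transport} we introduce the monodromy of a map out of factorization homology and study its behaviour under bordisms. In \S\ref{subsec:fillings} we show that it vanishes for a simply connected spin filling of a homology sphere. In \S\ref{subsec:invariance} we show that maps without monodromy are invariant under perfect groups, which proves Theorem~\ref{thm:symmetry}.

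\subsection{Monodromy and Bordisms}\label{subsec:transport}

\begin{defn}
Let $Y$ be a connected closed framed $3$-manifold and $f\colon\int_YA\to T$ a map in $\C$. We define $K(f)\subset\pi_1Y$ to be the set of elements $\gamma$ such that, for every $k\geq1$, the element $(\gamma,1,\dots,1)$ lies in the kernel of
\[ (\pi_1Y)^k\cong\pi_1\Conf_k(Y)\xrightarrow{\ \pi_1f_k\ }\pi_1\Map_\C(A^{\otimes k},T). \]
We say that $f$ \emph{has no monodromy} if $K(f)=\pi_1Y$.
\end{defn}

The set $K(f)$ is a normal subgroup, so it does not depend on the choice of base points. It depends only on the homotopy class of $f$. The map $f_k$ is equivariant for permutations of the points. Hence if $f$ has no monodromy, every $f_k$ is trivial on $\pi_1$.

The following is the key step of the paper.

\begin{propn}\label{propn:transport}
Let $V\colon Y_0\to Y_1$ be a bordism between connected closed framed $3$-manifolds that is a product over $U$. Let $f^1\colon\int_{Y_1}A\to T$ be a map, and put $f^0=f^1\circ Z(V)$. Let $\beta\colon B\to U$ be a map from a finite wedge of circles such that
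\begin{enumerate}[(a)]
\item the image of $\pi_1B$ in $\pi_1Y_1$ is contained in $K(f^1)$,
\item the image of $\pi_1B$ in $\pi_1Y_0$ is perfect.
\end{enumerate}
Then the image of $\pi_1B$ in $\pi_1Y_0$ is contained in $K(f^0)$.
\end{propn}

\begin{proof}
We keep the notation of Definitions~\ref{defn:product} and \ref{defn:ext}. Let $\omega$ be the composite
\[ \one\to\int_{N_0}A\xrightarrow{\ z\ }\int_{N_1}A. \]
Restricting the square in Definition~\ref{defn:ext}(2) along the unit of $\int_{N_0}A$, we see that the two composites
\begin{equation}\label{eq:two}
\begin{gathered}
\int_UA\to\int_{Y_0}A\xrightarrow{\ f^0\ }T,\\
\int_UA\xrightarrow{\ \id\otimes\omega\ }\int_UA\otimes\int_{N_1}A\to\int_{Y_1}A\xrightarrow{\ f^1\ }T
\end{gathered}
\end{equation}
are homotopic.

Fix $k\geq1$. After a homotopy, $\beta$ is piecewise smooth and lands in the interior of $U$. Choose open discs $D_2,\dots,D_k$ in the interior of $U$ whose closures are disjoint from each other and from $\beta(B)$. Let $U'$ be the complement of these closures in the interior of $U$, and put
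\[ L=D_2\amalg\cdots\amalg D_k\amalg\operatorname{int}N_1. \]
Then $U'$ and $L$ are disjoint open subsets of $Y_1$. By (F3), $\beta$ gives a family of framed discs in $U'$, and so a map $B\to\Map_\C(A,\int_{U'}A)$. We tensor with $\int_LA$, and compose with $\int_{U'\amalg L}A\to\int_{Y_1}A$ and with $f^1$. This produces a map
\[ b\colon B\to\Map_\C\Bigl(A\otimes\int_LA,\,T\Bigr)\simeq\lim_{(D\to L)}\Map_\C(A\otimes A(D),T). \]
The equivalence holds because tensoring with $A$ preserves sifted colimits.

Consider the component of $b$ at an object $D\to L$ with $j$ discs. It is the composite of $f^1_{1+j}$ with a map $B\to\Conf_{1+j}(Y_1)$, in which the first point moves along $\beta$ and the others stay fixed. Under \eqref{eq:pi1}, the latter map sends a loop $\gamma$ to $(\beta_*\gamma,1,\dots,1)$. By (a), every component of $b$ is therefore trivial on $\pi_1$.

Next, we have $\int_LA\simeq A^{\otimes(k-1)}\otimes\int_{N_1}A$. Precomposition with $\id\otimes\omega$ thus gives a map
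\[ \Map_\C\Bigl(A\otimes\int_LA,\,T\Bigr)\to\Map_\C(A^{\otimes k},T). \]
Let $b'$ be its composite with $b$. Then $b'$ is obtained from the family $B\to\Conf_k(U)$, given by $\beta$ and the discs $D_2,\dots,D_k$, by applying the second map in \eqref{eq:two}. Since the two maps in \eqref{eq:two} are homotopic, $b'$ is homotopic to the composite
\[ B\to\Conf_k(Y_0)\xrightarrow{\ f^0_k\ }\Map_\C(A^{\otimes k},T). \]

By \eqref{eq:pi1} and (b), the image of $\pi_1B$ in $\pi_1\Conf_k(Y_0)$ is a perfect subgroup of the first factor. So its image under $b'$ is perfect, and Proposition~\ref{propn:limit} shows that this image is trivial. As $k$ was arbitrary, the proof is complete.
\end{proof}

\subsection{Simply Connected Fillings}\label{subsec:fillings}

\begin{propn}\label{propn:filling}
Let $Y$ be a framed homology $3$-sphere and $X\colon Y\to\emptyset$ a simply connected spin bordism. Then $Z(X)\colon\int_YA\to\one$ has no monodromy.
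\end{propn}

\begin{proof}
Choose a handle decomposition of $X$ relative to $Y$ with no $0$-handles, ordered by index. This writes $X$ as a composite
\[ Y\xrightarrow{\ V_1\ }Y_1\xrightarrow{\ V_2\ }Y_2\xrightarrow{\ V_3\ }\emptyset, \]
where $V_1$ consists of the $1$-handles, $V_2$ of the $2$-handles, and $V_3$ of the remaining handles. The manifolds $Y_1$ and $Y_2$ are connected. Let $U_1\subset Y$ and $U_2\subset Y_1$ be the complements of the interiors of the attaching regions of the $1$-handles and the $2$-handles.

We first choose framings. All three levels inherit spin structures from $X$. The spin structure on $Y$ is unique, so the given framing lifts to a trivialization of the corresponding $\mathrm{Spin}(3)$-bundle. Over $U_1$ this bundle is identified with that of $Y_1$. Since $\mathrm{Spin}(3)=S^3$ is $2$-connected, the trivialization over $U_1$ extends over $Y_1$. In the same way, its restriction to $U_2$ extends over $Y_2$. With the resulting framings, $V_1$ is a product over $U_1$ and $V_2$ is a product over $U_2$. Put
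\[ f^2=Z(V_3),\qquad f^1=f^2\circ Z(V_2),\qquad f^0=f^1\circ Z(V_1)=Z(X). \]

The group $\pi_1Y_1$ is the free product of $\pi_1Y=\pi_1U_1$ with a free group. It is normally generated by the attaching circles of the $2$-handles, because $X$ is simply connected. Let $J$ be the kernel of $\pi_1U_2\to\pi_1Y_2$. The framed push-off of each attaching circle bounds a disc in $Y_2$, so it lies in $J$. The map $\pi_1U_2\to\pi_1Y_1$ is surjective. Hence the image of $J$ in $\pi_1Y_1$ is a normal subgroup containing the attaching circles, and so it is the whole group.

We can therefore lift a finite generating set of the subgroup $\pi_1Y\subset\pi_1Y_1$ to $J$. This gives a map $B\to U_2$ from a finite wedge of circles. The image of $\pi_1B$ in $\pi_1Y_2$ is trivial, and its image in $\pi_1Y_1$ is the perfect group $\pi_1Y$. Proposition~\ref{propn:transport}, applied to $V_2$, shows that $\pi_1Y\subset K(f^1)$.

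Now choose a map $B'\to U_1$ from a finite wedge of circles that is surjective on $\pi_1$. We have just seen that the image of $\pi_1B'$ in $\pi_1Y_1$ lies in $K(f^1)$, and its image in $\pi_1Y$ is perfect. Proposition~\ref{propn:transport}, applied to $V_1$, gives $K(f^0)=\pi_1Y$.
\end{proof}

\subsection{Invariance under Perfect Groups}\label{subsec:invariance}

\begin{lemma}\label{lem:homology}
Suppose a perfect group $G$ acts on a homology $3$-sphere $Y$ by orientation-preserving diffeomorphisms. Then $G$ acts trivially on $H_*(\Conf_k(Y))$ for all $k$.
\end{lemma}

\begin{proof}
If $M$ is an extension of a trivial $G$-module $M''$ by a trivial $G$-module $M'$, then $g\mapsto g-1$ defines a homomorphism $G\to\mathrm{Hom}(M'',M')$. This vanishes because $G$ is perfect. So the trivial $G$-modules are closed under extensions, as well as under subquotients.

We show by induction on $k$ that $H^*_c(\Conf_k(Y))$ is a trivial module. Filter $Y^k$ by the closed invariant subsets $Y^k_{\leq j}$ of tuples with at most $j$ distinct entries. Each difference $Y^k_{\leq j}\smallsetminus Y^k_{\leq j-1}$ is equivariantly a disjoint union of copies of $\Conf_j(Y)$. By the inductive hypothesis and the long exact sequences in compactly supported cohomology, $H^*_c(Y^k_{\leq k-1})$ is trivial. The module $H^*(Y^k)=H^*(Y)^{\otimes k}$ is also trivial, so one more long exact sequence completes the induction.

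The lemma follows by Poincar\'e duality, since $G$ preserves the orientation of $\Conf_k(Y)$.
\end{proof}

\begin{propn}\label{propn:invariance}
Suppose a perfect group $G$ acts on a framed homology $3$-sphere $Y$, preserving the framing. If $f\colon\int_YA\to T$ has no monodromy, then $f\circ\int_gA\simeq f$ for every $g\in G$.
\end{propn}

\begin{proof}
By \eqref{eq:yoneda} we may regard $f$ as a map of presheaves $E_Y\to h_T$ that is objectwise trivial on $\pi_1$. We construct a map $u\colon E_Y\to F$ that satisfies condition (a) of Lemma~\ref{lem:factor} and has $u\circ g\simeq u$ for all $g$. The lemma then shows that $f$ factors through $u$, which proves the proposition.

Let $(E_Y)_{hG}$ be the presheaf of homotopy orbits, which maps to the constant presheaf $BG$. Applying $\ZZ_\infty$ objectwise gives a commutative square of presheaves
\[
\begin{tikzcd}
(E_Y)_{hG}\arrow[r]\arrow[d] & P\arrow[d]\\
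BG\arrow[r] & BG^+,
\end{tikzcd}
\]
where $BG^+=\ZZ_\infty BG$. If $D$ has $k$ components, the fundamental group of $E_Y(D)_{hG}$ is an extension of $G$ by $(\pi_1Y)^k$, so it is perfect. By (B3), the horizontal maps are objectwise acyclic, and $P(D)$ and $BG^+$ are simply connected.

Let $F$ be the fibre of $P\to BG^+$ over the base point, and let $u\colon E_Y\to F$ be the induced map of vertical fibres. A presheaf over the constant presheaf $BG^+$ is the same as a functor $BG^+\to\mathcal{P}(\Disc)$. The square therefore makes $u$ equivariant, where $G$ acts on $F$ through $BG\to BG^+$. Since $BG^+$ is simply connected, each $g\in G$ acts on the presheaf $F$ by a map homotopic to the identity. Hence $u\circ g\simeq u$.

It remains to check condition (a). Let $Q$ be the fibre of $BG\to BG^+$, which has the homology of a point. Let $E'$ be the fibre of $E_Y(D)_{hG}\to BG^+$. Then $u(D)$ factors as
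\[ E_Y(D)\to E'\to F(D). \]
The second map is a base change of $E_Y(D)_{hG}\to P(D)$, so it is acyclic. The first is the inclusion of the fibre of a map $E'\to Q$. The group $\pi_1Q$ acts on the homology of this fibre through $G$, and so acts trivially by Lemma~\ref{lem:homology}. The Serre spectral sequence now shows that the first map is an isomorphism on homology. Thus $u(D)$ is an isomorphism on homology.

In particular, $F(D)$ is connected and $H_1(F(D))\cong H_1(\Conf_k(Y))=0$. Since $P(D)$ is simply connected, $\pi_1F(D)$ is a quotient of $\pi_2BG^+$ and is therefore abelian. So $F(D)$ is simply connected, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symmetry}]
By Proposition~\ref{propn:filling}, the map $Z(X)$ has no monodromy. By Definition~\ref{defn:ext}(1), $Z(g)$ is the map $\int_gA$. Now apply Proposition~\ref{propn:invariance}.
\end{proof}

\section{Corks}\label{sec:corks}

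We now pass from symmetries of homology spheres to smooth structures. In \S\ref{subsec:exchange} we use Theorem~\ref{thm:symmetry} to exchange two contractible fillings, at the cost of adding some homotopy $4$-spheres. In \S\ref{subsec:proof} we remove these using the cork theorem, and so prove Theorem~\ref{thm:main}.

\subsection{Exchanging Contractible Fillings}\label{subsec:exchange}

Let $X_0,X_1\colon Y\to\emptyset$ be contractible bordisms, so that $Y$ is a homology sphere. Write $\overline X_0\colon\emptyset\to Y$ for $X_0$ with the opposite orientation, and put
\[ \Sigma_0=\overline X_0\cup_YX_0,\qquad \Sigma_1=\overline X_0\cup_YX_1. \]
These are homotopy $4$-spheres. In the next statement the connected sums are taken in the interior, and $m\Sigma_0$ denotes the connected sum of $m$ copies of $\Sigma_0$.

\begin{propn}\label{propn:exchange}
For every extension $Z$ we have
\[ Z(X_1\,\#\,119\,\Sigma_0)=Z(X_0\,\#\,\Sigma_1\,\#\,118\,\Sigma_0) \]
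as maps $Z(Y)\to\one$.
\end{propn}

\begin{proof}
Let $G$ be the binary icosahedral group, a perfect group of $120$ unit quaternions. It acts on $D^4$ by left multiplication, and the action is free on $S^3$. Choose a closed ball $b\subset S^3$ whose translates are disjoint. Form the oriented connected sum $\widehat Y$ of $S^3$ with one copy $Y_g$ of $Y$ for each $g\in G$. Here $Y_e$ is attached at $b$, and $Y_g$ is attached at $gb$ by the translate of the same gluing map.

Then $\widehat Y$ is a homology sphere on which $G$ acts freely, preserving the orientation, with $h\in G$ carrying $Y_g$ identically to $Y_{hg}$. The quotient $\widehat Y/G$ is a closed oriented $3$-manifold and so admits a framing. We give $\widehat Y$ the pulled-back framing, which is $G$-invariant.

For a function $\xi\colon G\to\{0,1\}$, let $X_\xi\colon\widehat Y\to\emptyset$ be the boundary connected sum of $D^4$ with the manifolds $X_{\xi(g)}$, attached at the balls $gb$. This bordism is contractible. Define $h\xi$ by $(h\xi)(hg)=\xi(g)$. The action of $h$ on $\widehat Y$ extends to a diffeomorphism $X_\xi\to X_{h\xi}$, which is linear on $D^4$ and permutes the other summands. By Theorem~\ref{thm:symmetry},
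\begin{equation}\label{eq:exchange}
Z(X_\xi)=Z(X_{h\xi})\circ Z(h)=Z(X_{h\xi}).
\end{equation}

Let $R\colon Y\to\widehat Y$ be the bordism formed by the same boundary connected sum from $D^4$, a copy of $Y\times[0,1]$ at $e$, and a copy of $\overline X_0$ at each $g\neq e$. The cylinder is attached along a ball in $Y\times\{1\}$. Gluing two boundary connected sums along their common boundary gives the connected sum of the glued summands. Therefore
\[ R\cup_{\widehat Y}X_\xi\;\cong\;X_{\xi(e)}\;\#\;\mathop{\#}_{g\neq e}\Sigma_{\xi(g)} \]
as bordisms from $Y$ to $\emptyset$.

Now let $\xi$ take the value $1$ only at $e$, and choose $h\neq e$. Composing \eqref{eq:exchange} with $Z(R)$ gives the stated equation.
\end{proof}

\subsection{Proof of the Main Theorem}\label{subsec:proof}

We need two results from $4$-manifold topology. The first is Wall's theorem \cite{Wall} that simply connected closed oriented smooth $4$-manifolds with isomorphic intersection forms are smoothly $h$-cobordant. The second is the cork theorem of Curtis, Freedman, Hsiang and Stong \cite{CFHS} and of Matveyev \cite{Mat}. The form below includes the addenda proved in Kirby's account \cite{Kir}.

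\begin{thm}[Cork Theorem]\label{thm:cork}
Let $W_0$ and $W_1$ be $h$-cobordant simply connected closed oriented $4$-manifolds. Then there are a bordism $C\colon\emptyset\to Y$ and contractible bordisms $X_0,X_1\colon Y\to\emptyset$ such that $W_i\cong C\cup_YX_i$ for $i=0,1$. Moreover, they can be chosen so that both $\overline X_0\cup_YX_0$ and $\overline X_0\cup_YX_1$ are diffeomorphic to $S^4$.
\end{thm}

The last assertion expresses the fact that $X_0\times[0,1]$ and the contractible $h$-cobordism from $X_0$ to $X_1$ can both be taken to be $5$-balls.

\begin{propn}\label{propn:sum}
Let $W_0$ and $W_1$ be simply connected closed oriented $4$-manifolds with isomorphic intersection forms, and let $V$ be a connected non-empty bordism. Then $Z(V\#W_0)=Z(V\#W_1)$ for every extension $Z$.
\end{propn}

\begin{proof}
By Wall's theorem we can decompose $W_0$ and $W_1$ as in Theorem~\ref{thm:cork}. For these $X_0$ and $X_1$ we have $\Sigma_0\cong\Sigma_1\cong S^4$. Proposition~\ref{propn:exchange} then says that $Z(X_0)=Z(X_1)$.

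Form the connected sum with $V$ inside $C$. If $V$ is a bordism from $Y'$ to $Y''$, then $V\#C$ is a bordism from $Y'$ to $Y''\amalg Y$, and
\[ Z(V\#W_i)=\bigl(\id_{Z(Y'')}\otimes Z(X_i)\bigr)\circ Z(V\#C). \]
The right-hand side does not depend on $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is the case $V=S^4$ of Proposition~\ref{propn:sum}.

For (ii), let $X_0$ and $X_1$ be arbitrary contractible bordisms from $Y$ to $\emptyset$. The manifolds $\Sigma_0$ and $\Sigma_1$ are simply connected and have the same intersection form as $S^4$. By Proposition~\ref{propn:sum}, forming a connected sum with either of them does not change the value of $Z$ on a connected bordism. Proposition~\ref{propn:exchange} therefore gives
\[ Z(X_1)=Z(X_1\,\#\,119\,\Sigma_0)=Z(X_0\,\#\,\Sigma_1\,\#\,118\,\Sigma_0)=Z(X_0).\qedhere \]
\end{proof}

\end{document}
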